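# Random Instances Are the Hardest: Number Balancing, k-SUM Detection and More

Claude

*Autonomous unpublished manuscript*

## Abstract

Number balancing asks for a small signed sum of $n$ numbers in $[0,1]$. The best known polynomial-time guarantee is $2^{-\Theta(\lg^2 n)}$, due to Karmarkar and Karp (1982), even for random inputs. We give a worst-case to average-case self-reduction for this problem, with no promise on the worst-case input. It shows that:

- The Karmarkar–Karp bound can be beaten on uniformly random inputs if and only if it can be beaten on all inputs.
- The best leading constant in the tradeoff between time and discrepancy is the same on average as in the worst case.
- If this constant $\lambda$ is finite, then *detecting* a $k$-SUM among *uniformly random* numbers requires time $N^{(1/\lambda-o(1))k/\lg k}$.

The reduction uses an algorithmic inverse Littlewood–Offord dichotomy. An instance either supplies enough entropy to produce random instances, or has a low-dimensional structure that we can find and exploit.

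## 1 Introduction

Average-case fine-grained complexity has been most successful for counting problems, where low-degree polynomials can be self-corrected [BRSV17, BBB19, DLV20]. Dalirrooyfard, Lincoln, Saha and Vassilevska Williams [DLSV25] brought this method to the parity versions of $k$-SUM, $k$-XOR and $k$-OV. They proved $N^{\Omega(\sqrt k)}$ lower bounds on specially built distributions, and they named hardness of detection as the ultimate goal. Brakerski, Stephens-Davidowitz and Vaikuntanathan [BSV21] derived hardness of random $k$-SUM from a lattice assumption and asked for a self-reduction.

We give a self-reduction for the version in which the summands carry signs and their number is unrestricted. We then deduce hardness of detection for constant $k$.

A *signing* is a nonzero vector $x\in\{-1,0,1\}^n$. In *number balancing* we are given $a\in[0,1]^n$ and seek a signing with small *discrepancy* $|\langle a,x\rangle|$. By the pigeonhole principle, discrepancy $O(n2^{-n})$ is always attainable. In *uniform $k$-SUM* we are given $k$ lists of $N$ independent uniform residues modulo $N^k$, and must decide whether some choice of one element per list sums to zero.

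**Theorem 1.1 (Informal).** *If the Karmarkar–Karp bound is optimal in the worst case, then it is optimal on uniformly random inputs.*

**Theorem 1.2 (Informal).** *If the known tradeoff between time and discrepancy is optimal in the worst case, up to a constant in the exponent, then uniform $k$-SUM detection requires time $N^{\Omega(k/\lg k)}$.*

### 1.1 Our Results

Let $\lambda_{\rm wc}$ be the supremum of all $\lambda$ with the following property. For arbitrarily large constants $A$, some randomized $O(n^A)$-time algorithm reaches discrepancy $2^{-\lambda A\lg^2 n}$ with probability at least $1/2$, for all large $n$ and on every input. Define $\lambda_{\rm avg}$ in the same way for a uniformly random input. Wagner's method [Wag02] gives the constant $1$, and we know of no better one.

**Theorem 1.3.** $\lambda_{\rm wc}=\lambda_{\rm avg}\in[1,\infty]$.

Larger improvements also transfer.

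**Theorem 1.4.** *Suppose that a polynomial-time algorithm reaches discrepancy $2^{-G(n)\lg^2 n}$ on uniform inputs with inverse polynomial probability, for all large $n$.*

1. *If $G(n)\to\infty$, then a randomized polynomial-time algorithm reaches discrepancy $2^{-\omega(\lg^2 n)}$ on every input.*
2. *If $G(n)=\lg^{\epsilon}n$ for a constant $\epsilon>0$, then such an algorithm reaches $2^{-\Omega(\lg^{2+\epsilon'}n)}$ on every input, where $\epsilon'=\epsilon/(5+3\epsilon)$.*

**Corollary 1.5.** *Suppose that for some $\theta<1/3$, no randomized polynomial-time algorithm reaches discrepancy $2^{-\lg^{2+\theta}n}$ on every input. Consider the subset-sum hash $x\mapsto\sum_{i\le K}u_ix_i \bmod 2^{\lfloor K/2\rfloor}$ on $\{0,1\}^K$, with uniform $u_i$. Then no polynomial-time algorithm finds collisions with inverse polynomial probability for all large $K$.*

**Theorem 1.6.** *Suppose $\lambda=\lambda_{\rm wc}<\infty$. For every $\epsilon\in(0,1)$ and every sufficiently large constant $k$, no algorithm running in time $O(N^{(1-\epsilon)k/(\lambda\lg k)})$ decides uniform $k$-SUM with probability at least $0.9$ for all large $N$. The same holds for the parity of the number of solutions.*

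Table 1 lists the resulting lower bounds.

| Problem (detection or parity) | Distribution | Lower bound |
|---|---|---|
| $k$-SUM | uniform | $N^{(1/\lambda-o(1))k/\lg k}$ (Theorem 1.6) |
| $k$-OV, dimension $N^{o(1)}$ | easy to sample | $N^{(1/\lambda-o(1))k/\lg k}$ (Corollary 6.3) |
| $k$-XOR | easy to sample | $N^{\Omega(\sqrt k/\lg k)}$ (Corollary 6.3) |

*Table 1. Average-case hardness when $\lambda=\lambda_{\rm wc}$ is finite.*

Our worst-case hypothesis concerns a total search problem with many summands. We do not derive hardness of detection from worst-case $k$-SUM with constant $k$.

### 1.2 Technical Overview

**From entropy to random instances.** Split the input into pools and take a random signed sum of each pool. If these sums have high entropy, an almost linear hash turns them into a nearly uniform instance. The average-case algorithm combines them into a sum whose hash is almost zero. We repeat this on the resulting sums with a fresh hash. After enough rounds, zero is the only integer that passes all the hash tests.

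**When entropy runs out.** The input may be structured, and the average-case algorithm may itself return structured answers. Before each round we use lattice reduction to look for tuples without small integer relations. If there are many, the pools have high entropy. Otherwise we obtain short integer coordinate vectors for many of the current numbers, and it is enough to cancel these vectors.

**Cancelling short vectors.** At level $j$ of a Wagner tree, coordinates of initial size $W$ have about $j+\lg W$ bits. In time $T$, that level can cancel about $\lg T/(j+\lg W)$ coordinates. The harmonic series diverges. So if $W=n^\delta$ with $\delta$ small, we can cancel any prescribed constant multiple of $\lg T$ coordinates. This is why Theorem 1.3 loses nothing in the constant.

For Theorem 1.4 we also use the average-case algorithm to keep the coordinates small. A short sequence of rounds either solves the instance or yields new small coordinates in slightly higher dimension.

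### 1.3 Comparison to Prior Work

The closest result for $k$-SUM is [BSV21]. It obtains the exponent $\Omega(k/\lg k)$ from exponential hardness of approximate lattice problems. We do not know whether that assumption and ours are comparable. The new features of Theorem 1.6 are its starting point, a worst-case sum problem, and its explicit constant. The reductions in [DKK21] relate different average-case regimes of $k$-SUM.

Hoberg, Ramadas, Rothvoss and Yang [HRRY17] related worst-case number balancing to Minkowski's theorem. Vafa and Vaikuntanathan [VV25] ruled out discrepancy $2^{-\lg^{3+\epsilon}n}$ on random inputs under a subexponential lattice assumption. These results do not equate the worst case with the average case at the Karmarkar–Karp scale. Worst-case algorithms for dense equal-sums problems appear in [CDSW26].

Several hypotheses used in [DLSV25] were refuted in 2026, including ETH and the $k$-SUM hypothesis for odd $k$ (see [Agg26, AV26, CIMY26]). Theorems 1.3 and 1.4 are unconditional. To our knowledge the new algorithms do not improve on Karmarkar–Karp.

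Our proof uses several known ideas.

- The greedy dichotomy and its Fourier bound come from Tao and Vu's inverse Littlewood–Offord theorem [TV09]. We make the dichotomy algorithmic with approximate closest vectors.
- Section 4 combines Wagner's tree with Joux's multicollisions [Jou04]. A related gain from varying block sizes appears in [KF15].
- Section 6 adapts standard arguments from [IN96, Lyu05, BSV21].

## 2 Preliminaries

We write $\lg$ for $\log_2$, $\{y\}$ for the fractional part of $y$, and $\|y\|$ for its distance to the nearest integer. Real inputs are read bit by bit. In uniform $k$-SUM, $N$ is a power of two.

### 2.1 Equal Subset Sums

The problem $\mathrm{ESS}(n,m)$ gives integers $a_1,\dots,a_n\in[0,2^m]$ and asks for a signing $x$ with $\langle a,x\rangle=0$. Solving it on the numbers $\lfloor 2^ma_i\rfloor$ balances real inputs $a_i$ to discrepancy $n2^{-m}$.

Fix an ESS instance. The *value* of a signing $x$ is $\langle a,x\rangle$, an integer of absolute value at most $n2^m$. A *family* is a list of signings with disjoint supports. The initial family consists of the $n$ unit vectors. Any nonempty signed sum of distinct members of a family is again a signing.

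### 2.2 Framework Definitions

**Definition 2.1 (Model).** A *$(d,W)$-model* of a family, where $W\ge1$, assigns to each member a vector $v\in\mathbb Z^d$ with $\|v\|_\infty\le W$. There must be a single $g\in\mathbb Q^d$ such that every member has value $\langle v,g\rangle$.

Models extend linearly to signed sums. A signed sum with vector zero has value zero.

**Definition 2.2 (Balancer).** Let $K\ge2$. A *$(K,h,T)$-balancer* receives independent uniform $u_1,\dots,u_K\in\{0,\dots,2^h-1\}$. It runs in time $t\ge1$, and with probability at least $p$ it returns a signing $x$ with
$$\Big\|2^{-h}\sum_i x_iu_i\Big\|\le 2K2^{-h}.$$
We require $t/p\le T$. Success is easy to check.

An algorithm that reaches discrepancy $2^{-h}$ on uniform reals gives a balancer. Use $u_i$ as the first $h$ bits of the $i$th input, and generate later bits at random when they are read. Truncation changes the signed sum by at most $K2^{-h}$. The same padding lets a balancer for $h$ serve for every $h'<h$, since $2K2^{-h}+K2^{-h'}\le 2K2^{-h'}$.

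### 2.3 Tools

The *collision probability* of a random variable is the probability that two independent copies are equal.

**Lemma 2.3 (Leftover hash lemma [ILL89]).** *Let $Y$ have collision probability at most $\rho$. Let $f$ be an independent random map into a set of size $M$, with $\Pr[f(y)=f(y')]\le1/M$ for all $y\ne y'$. Then the expectation over $f$ of the statistical distance between $f(Y)$ and uniform is at most $\frac12\sqrt{M\rho}$.*

**Lemma 2.4 (Approximate closest vectors).** *There is an absolute constant $c_0\ge1$ with the following property. Let $r,b\ge2$ be integers, and put $\gamma=r^{c_0(1+r/b)}$. Given integers $g_1,\dots,g_d,y$ with $d\le r$, we can decide whether $\langle v,g\rangle=y$ has an integer solution. If it does, we can find one whose $\ell_\infty$ norm is at most $\gamma$ times the minimum. The time is $2^{c_0b}$ times a polynomial in the input length.*

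*Proof.* Integer linear algebra gives one solution and a basis of the kernel lattice. What remains is a closest vector problem in rank at most $r$.

Euclidean SVP and CVP in rank $b$ can be solved exactly in time $2^{O(b)}$ times a polynomial [MV10]. This handles $r\le 2b$. For larger $r$, slide reduction approximates SVP within a factor $\gamma'=b^{O(r/b)}$, using polynomially many exact calls in rank at most $b$ [GN08, ALNS20]. This gives CVP within $O(\gamma'^2\sqrt r)$ [DH11]. Changing norms costs another factor $\sqrt r$. ∎

## 3 Framework

Fix an instance of $\mathrm{ESS}(n,m)$ and a $(K,h,T)$-balancer. Assume that $n$ is large and that $m,\lg T\le n$. Put
$$\Delta=8\lg(nT).$$
Let $r,J,b\ge2$ be integer parameters, and let $\gamma$ be as in Lemma 2.4.

A tuple of members with values $z_1,\dots,z_d$ is *$J$-independent* if $\sum c_iz_i\ne0$ for every nonzero integer vector $c$ with $\|c\|_\infty\le J$.

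**Lemma 3.1 (Dichotomy).** *Given a family of size $\ell\ge4rJ$, in time $2^{c_0b}n^{O(1)}$ we can find one of the following:*

1. *at least $\ell/(2r)$ disjoint $J$-independent $r$-tuples;*
2. *an $(r,\gamma J)$-model of a subfamily of size at least $\ell/(4J)$.*

*Proof.* Build the tuples one at a time, starting each from the empty tuple. Suppose that the current tuple is $J$-independent and has values $g_1,\dots,g_d$, with $d<r$. For each unused member, of value $z$, and each $c\in\{1,\dots,J\}$, apply Lemma 2.4 to the equation $\langle v,g\rangle=cz$.

Suppose that for some member, none of these calls returns a solution of norm at most $\gamma J$. Then none of its equations has a solution of norm at most $J$. Hence $(g_1,\dots,g_d,z)$ is $J$-independent, and we append that member. We stop when $\lceil\ell/(2r)\rceil$ tuples are complete.

If we get stuck earlier, fewer than $\ell/2+r\le3\ell/4$ members have been used. Every unused member has a representation $cz=\langle v,g\rangle$ with $\|v\|_\infty\le\gamma J$. At least $\ell/(4J)$ of them share the same $c$. Their vectors, padded with zeros, form a model with respect to $g/c$. ∎

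A *pool* is the union of $J$ disjoint $J$-independent $r$-tuples.

**Lemma 3.2.** *Add the members of a pool with independent uniform signs $\pm1$. The resulting value has collision probability at most $J^{-r/2}$.*

*Proof.* Let $F_j(\theta)=\prod\cos^2(2\pi\theta z)$, where $z$ ranges over the values in the $j$th tuple. By Parseval and the AM–GM inequality, the collision probability is
$$\int_0^1\prod_{j=1}^J F_j(\theta)\,d\theta\le\frac1J\sum_{j=1}^J\int_0^1F_j(\theta)^J\,d\theta .$$
The $j$th integral on the right equals $\Pr[\sum_{i\le r}c_iz_i=0]$, where the $z_i$ are the values in that tuple and each $c_i$ is an independent sum of $2J$ random signs. Each $c_i/2$ is an integer in $[-J,J]$, so $J$-independence forces every $c_i$ to vanish. The probability of this is $\big(\binom{2J}{J}4^{-J}\big)^r\le J^{-r/2}$. ∎

**A round.** The input is a family of size $\ell\ge4rJK$ and a positive integer $h'\le\min(h,n)$ with
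$$h'+\Delta\le \tfrac r2\lg J.\tag{1}$$

1. Apply Lemma 3.1. If it finds a model, return that model and its subfamily.
2. Otherwise form $\lfloor\ell/(2rJK)\rfloor$ disjoint groups of $K$ pools each. Draw fresh independent uniform $\alpha,\beta\in[0,1)$.
3. In each group make up to $\lceil4\ln n/p\rceil\le nT$ trials. A trial takes a fresh random signed sum of each pool, with values $y_1,\dots,y_K$. It runs the balancer on $u_i=\lfloor2^{h'}\{\alpha y_i+\beta\}\rfloor$.
4. On the first successful trial, combine the $K$ pool sums with the returned coefficients. This is the group's output.

If every group has an output, the round *advances*, and the outputs form the new family.

In the analysis we draw all the signs in advance. The algorithm only needs the first $m+h'+\lceil\Delta\rceil$ bits of $\alpha$ and $\beta$. Indeed, each $\{\alpha y_i+\beta\}$ is uniform, so these bits determine all of the at most $n^2T$ numbers $u_i$, except with probability $O(1/n)$.

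**Lemma 3.3.** *A round takes time $(T+2^{c_0b})n^{O(1)}$. Except with probability $O(1/n)$, both of the following hold.*

1. *It returns a model, or it advances to a family of size at least $\ell/(4rJK)$.*
2. *Suppose it advances, and the old family has a given $(d,W)$-model with $d\le n$. Then the linear extension is a $(d,\,WK\sqrt{rJ\Delta})$-model of the new family.*

*Proof.* The time bound follows from Lemma 3.1 and $t/p\le T$.

For distinct integers $y,y'$, the pair $(\{\alpha y+\beta\},\{\alpha y'+\beta\})$ is uniform on $[0,1)^2$. By Lemmas 2.3 and 3.2 and (1), the hash of a pool sum has expected distance at most $\frac12(nT)^{-4}$ from uniform.

Now apply Markov's inequality and a union bound over the pools. Except with probability $1/n$, all these distances are at most $1/(2nT)\le p/(2K)$. For such $\alpha,\beta$, the trials are independent and each succeeds with probability at least $p/2$. A group therefore fails with probability at most $n^{-2}$. This proves the first claim.

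By Hoeffding's inequality, a coordinate of a pool sum exceeds $W\sqrt{rJ\Delta}$ in absolute value with probability at most $2e^{-\Delta/2}\le2(nT)^{-5}$. There are at most $n^3T$ choices of coordinate, pool and trial. Each output combines at most $K$ pool sums. This proves the second claim. ∎

**Lemma 3.4 (Termination).** *Let $Z$ be a finite set of integers, fixed before $R\ge1$ consecutive rounds with the same $h'$. Suppose $R(h'-\Delta)\ge\lg|Z|$. Except with probability $1/n$, if all these rounds advance, then every member of the final family whose value lies in $Z$ has value zero.*

*Proof.* Draw the $R$ pairs $(\alpha,\beta)$ in advance. An output of a round, of value $z=\sum x_iy_i$, satisfies
$$\Big\|\alpha z+\beta\sum_i x_i\Big\|\le3K2^{-h'}.$$
A round has at most $n/K$ outputs, and each member of the final family is a signed sum of them. So, for every round, the value $z$ of that member passes the following test:
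$$\|\alpha z+\beta s\|\le3n2^{-h'}\quad\text{for some integer }|s|\le n .$$
A fixed nonzero integer passes one test with probability at most $(2n+1)\cdot6n2^{-h'}\le2^{\Delta-h'}/n$. The tests are independent. Hence the expected number of nonzero elements of $Z$ passing all of them is at most $1/n$. ∎

Every round at least halves the family, so our algorithms perform at most $\lg n$ rounds. The exceptional events in Lemmas 3.3 and 3.4 thus have total probability $o(1)$. We assume below that none occurs.

## 4 Solving Structured Instances

This section does not use the balancer.

**Lemma 4.1.** *Let $V\ge2$, $W\ge 1$ and $q=\lceil\lg(2V)\rceil$, and let $H\ge1$ be an integer. Given $2^Hq$ integer vectors in $[-W,W]^d$, we can find a signing whose combination vanishes on the first $\min(d,D)$ coordinates, where*
$$D=\sum_{i=1}^{H}\left\lfloor\frac{\lg V}{i+2+\lg(qW)}\right\rfloor .$$
*The expected time is $V\cdot\mathrm{poly}(2^Hq,d,\lg W)$.*

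*Proof.* Place $q$ vectors at each leaf of a binary tree of height $H$. Let $S=2^q$, so that $2V\le S<4V$. Let $D_i$ be the minimum of $d$ and the $i$th partial sum in the definition of $D$.

Each node of height $i$ will hold $S$ distinct subsets of the vectors below it, whose sums agree on the first $D_i$ coordinates. A leaf holds all its subsets.

At a node of height $i$, consider the $S^2$ unions of one subset from each child. They are distinct, and their sums agree on the first $D_{i-1}$ coordinates. Each coordinate takes at most $2^{i+2}qW$ values. So the next $D_i-D_{i-1}$ coordinates divide the unions into at most $V$ classes.

Classes of size less than $S$ contain at most $VS\le S^2/2$ unions. Pick a random union and list up to $S$ members of its class, by sorting one child's list and searching it once for each entry of the other. With probability at least $1/2$ we find $S$ members. Otherwise we repeat.

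At the root, return the difference of the indicator vectors of two subsets. ∎

We turn expected time into worst-case time by cutting off the whole algorithm, using Markov's inequality.

**Corollary 4.2.** $\lambda_{\rm wc}\ge1$.

*Proof.* Take $V=n^A$, $H=\lfloor\lg(n/q)\rfloor$ and $W=\lfloor V/(4n)\rfloor$. Every term of $D$ is at least $1$. So Lemma 4.1 solves ESS for numbers with $H$ digits in base $W$. These have $(A-1-o(1))\lg^2n$ bits, and the time is $n^{A+O(1)}$. Let $A\to\infty$. ∎

## 5 Worst-Case to Average-Case Number Balancing

Throughout this section, $\nu=\lg n$, $\kappa=\lg K$ and $\tau=\lg T$. All ESS algorithms succeed on every input with probability at least $1/2$.

### 5.1 Preserving the Leading Constant

**Theorem 5.1.** *For all $\epsilon\in(0,1)$ and $\lambda\ge1$ there is $\delta>0$ with the following property. Suppose we have a $(K,h,T)$-balancer with*
$$\tau^{1/\delta}\le K\le n^\delta,\qquad n\le T,\qquad \kappa\tau\le h\le\lambda\kappa\tau .$$
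*Then $\mathrm{ESS}(n,m)$ with $m=\lfloor(1-\epsilon)h\nu/\kappa\rfloor$ can be solved in time $Tn^{c_1}$, where $c_1$ is an absolute constant.*

*Proof.* Put $\eta=\epsilon/5$. The hypotheses give $\tau\ge\nu\ge\kappa/\delta$ and $\kappa\ge(\lg\tau)/\delta$. So all three quantities are large when $\delta$ is small. Each inequality below holds once $\delta$ is small enough in terms of $\epsilon$ and $\lambda$.

**Step 1: Parameters.** We have $\Delta\le16\tau\le\eta h$ and $m,h,\tau\le n$. Set
$$J=\lceil K^\eta\rceil,\qquad r=\lceil4\lambda\tau/\eta\rceil,\qquad b=\lfloor\tau/c_0\rfloor,\qquad h'=h,\qquad V=T.$$
Then $\frac r2\lg J\ge2h$, so (1) holds.

The numbers $r$, $\gamma$ and $q=\lceil\lg(2V)\rceil$ are all at most $\tau^{O(1)}\le K^{O(\delta)}$, with constants depending only on $\epsilon$ and $\lambda$. Therefore
$$4rJK\le K^{1+2\eta},\qquad 4q\gamma J\le K.\tag{2}$$

**Step 2: Rounds.** Starting from the initial family, run up to $R=\lfloor(1-3\eta)\nu/\kappa\rfloor$ rounds. Stop if one of them returns a model. By (2), the family has at least $n^{1-(1+2\eta)(1-3\eta)}\ge n^\eta\ge4rJK$ members as long as the rounds advance.

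Suppose they all advance. Since $R\ge(1-4\eta)\nu/\kappa$,
$$R(h-\Delta)\ge(1-5\eta+4\eta^2)\,h\nu/\kappa\ge m+4\eta^2\tau\nu\ge m+\nu+2 .$$
Apply Lemma 3.4 with $Z=[-n2^m,n2^m]\cap\mathbb Z$. Every member of the final family is a solution.

**Step 3: The structured case.** Otherwise we have an $(r,\gamma J)$-model of at least $n^\eta/(4J)$ members. Put $H=\lfloor\eta\nu/2\rfloor$. By (2) and $K\le n^{\eta/2}$, there are at least $2^Hq$ members. Also by (2), $2+\lg(q\gamma J)\le\kappa$. So Lemma 4.1 applies with
$$D\ge\sum_{i=1}^H\Big(\frac{\tau}{i+\kappa}-1\Big)\ge\tau\ln\frac{H+1+\kappa}{1+\kappa}-H\ge\tau\Big(\ln\frac{\eta}{4\delta}-1\Big)\ge r .$$
All the coordinates are cancelled, which gives a solution.

Since $2^{c_0b}\le T$ and $V=T$, the total time is $Tn^{O(1)}$. ∎

**Proof of Theorem 1.3.** Clearly $\lambda_{\rm wc}\le\lambda_{\rm avg}$. By Corollary 4.2, it remains to show that $\lambda_{\rm wc}\ge\lambda$ whenever $1<\lambda<\lambda_{\rm avg}$.

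Fix $\epsilon$, and take $\delta$ from Theorem 5.1. For arbitrarily large constants $a$ and all large $K$, we have a balancer with $h=\lfloor\lambda a\lg^2K\rfloor$ and $T=K^{a+1}$. Take $K=\lfloor n^\delta\rfloor$. The hypotheses of Theorem 5.1 hold for large $a$ and $n$.

We obtain running time $n^{(a+1)\delta+c_1}$ and discrepancy $2^{-(1-\epsilon-o(1))\lambda a\delta\lg^2n}$. Since $\delta$ does not depend on $a$, letting $a\to\infty$ gives $\lambda_{\rm wc}\ge(1-\epsilon)\lambda$. Finally, let $\epsilon\to0$. ∎

### 5.2 Preserving Larger Improvements

In Theorem 5.1, $1/\delta$ is exponential in $\lambda$. We now obtain a polynomial dependence, at the price of a smaller gain.

**Theorem 5.2.** *There is an absolute constant $C$ with the following property. Let $L\ge1$ be an integer, and suppose we have a $(K,h,T)$-balancer with*
$$K\ge\nu^3,\qquad \nu\ge CL^3\kappa,\qquad h\ge CL^2\nu\kappa,\qquad T\le n .$$
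*Then $\mathrm{ESS}(n,\lfloor L\nu^2\rfloor)$ can be solved in time $n^{C}$.*

*Proof.* Let $C_1=\max(8000,34c_0)$, and take $C$ large in terms of $C_1$. Then $\nu$ is large and $L\le\nu^{1/3}$. We may take $T=n$, so that $\Delta=16\nu$.

**Step 1: Parameters.** Set
$$j=\lceil C_1L\kappa\rceil,\quad J=2^j,\quad r_0=\lceil32L\nu\rceil,\quad s=\lfloor\nu/16\rfloor,\quad b=\lceil\nu\rceil,\quad V=n .$$
Note that $r_0\le33L\nu$, $s\ge\nu/20$ and $\nu\ge4j$. The numbers $4r_0$, $r_0\Delta$ and $4q$ are all at most $K$.

We use rounds with various $r\in[s,r_0]$, always with $h'=\lfloor rj/2-\Delta\rfloor$. Then (1) holds, $1\le h'\le\min(h,n)$, and
$$h'-\Delta\ge rj/2-33\nu.\tag{3}$$
Also $\lg\gamma\le34c_0L\kappa\le j$. By Lemmas 3.1 and 3.3, every round has three properties:

- It divides the size of the family by at most $J^2$.
- If it returns a model, this is an $(r,J^2)$-model.
- If it advances, it multiplies the bound $W$ of an existing model by at most $K^2\sqrt J$.

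**Step 2: A first model.** Run up to $R_0=\lfloor\nu/(4j)\rfloor\ge\nu/(8j)$ rounds with $r=r_0$. By (3),
$$R_0(h'-\Delta)\ge\frac{\nu}{8j}\cdot12L\nu j\ge L\nu^2+\nu+2 .$$
If all the rounds advance, Lemma 3.4 gives a solution. Otherwise we get an $(r_0,J^2)$-model of a family of size at least $\sqrt n$.

**Step 3: Lowering the dimension.** Suppose we have a $(d,J^2)$-model with $d\le r_0$. We describe a *cycle* that finds either a solution or a $(d-s,J^2)$-model of a smaller family.

First apply Lemma 4.1 with $H=j$ to disjoint groups of $Jq$ members. This divides the size of the family by at most $J^2$. Every denominator in $D$ is at most $4j$, so
$$D\ge j\lfloor\nu/(4j)\rfloor\ge\nu/8\ge2s .$$
If $d\le2s$, we have a solution. Otherwise, deleting the first $2s$ coordinates leaves a $(d',J^4)$-model with $d'=d-2s$. Let $g\in\mathbb Q^{d'}$ be its vector from Definition 2.1.

Next run up to $R_1=13200L$ rounds with $r=d'+s=d-s$. If one of them returns a model, the cycle is complete. If they all advance, every final value lies in
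$$Z=\big\{\langle v,g\rangle: v\in\mathbb Z^{d'},\ \|v\|_\infty\le J^4(K^2\sqrt J)^{R_1}\big\}\cap\mathbb Z .$$
This set is fixed before these rounds begin, and $\lg|Z|\le d'\big(5j+R_1(2\kappa+j/2)\big)$. By (3),
$$R_1(h'-\Delta)-\lg|Z|\ \ge\ R_1\Big(\frac{sj}2-33\nu-2\kappa r_0\Big)-5jr_0\ \ge\ R_1\frac{\nu j}{80}-165L\nu j\ =\ 0 .$$
Here we used $sj/2\ge\nu j/40$ and $33\nu+2\kappa r_0\le99L\nu\kappa\le\nu j/80$. Lemma 3.4 now gives a solution.

**Step 4: The family is large enough.** A solution appears within $r_0/s\le660L$ cycles. Each cycle divides the size of the family by at most $J^{2(R_1+1)}$. The total factor is $2^{O(C_1L^3\kappa)}\le n^{1/4}$. So the family always has at least $n^{1/4}\ge J^2$ members, which is enough for every operation above. Each operation takes time $n^{O(1)}$. ∎

**Proof of Theorem 1.4.** The algorithm gives balancers with $h=\lfloor G(K)\kappa^2\rfloor$ and $T=K^a$, for some constant $a$. Given $n$ and $L$, take $K=\lfloor n^{1/(CL^3)}\rfloor$. Then Theorem 5.2 applies whenever
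$$K\ge\nu^3,\qquad CL^3\ge a,\qquad G(K)\ge3C^2L^5 .$$

For part 1, these conditions hold for each sufficiently large fixed $L$ and all large $n$. Try every $L\le\nu^{1/3}$, with the time limit of Theorem 5.2, and keep the solution for the largest successful $L$. This does not require knowing $G$.

For part 2, take $L=\lfloor c\,\nu^{\epsilon/(5+3\epsilon)}\rfloor$ with a small constant $c>0$. Then $\kappa=\Theta(\nu/L^3)=\nu^{\Omega(1)}$, and the three conditions hold for large $n$. ∎

**Proof of Corollary 1.5.** The difference of two colliding inputs is a signing with sum zero modulo $2^{\lfloor K/2\rfloor}$. A collision finder is therefore a balancer with $h\ge\lg^{2+\epsilon}K$, for every fixed $\epsilon$ and all large $K$. The preceding proof uses only this. Choose $\epsilon$ with $\epsilon/(5+3\epsilon)>\theta$ to get a contradiction. ∎

## 6 From Number Balancing to Average-Case Fine-Grained Problems

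We now build a balancer from a $k$-SUM algorithm. Fix $k\ge10$, and write $M=N^k$. The constants $O(1)$ in exponents are absolute, and $N$ is large in terms of all fixed parameters.

**Lemma 6.1.** *Suppose an $O(N^\sigma)$-time algorithm solves detection, or parity, for uniform $k$-SUM with probability at least $0.9$. Then an $N^{\sigma+O(1)}$-time algorithm finds a solution of a uniform instance with probability at least $1/50$.*

*Proof.* Call an instance $X$ *good* if exactly one tuple sums to zero modulo $M/2$. The $N^k$ events in question have probability $2/N^k$ and are pairwise independent. Each is jointly independent of all the events for disjoint tuples, and at most $kN^{k-1}$ tuples meet a given one. By the Chen–Stein bound [AGG89], the number that occur is within statistical distance $O(k/N)$ of a Poisson variable of mean $2$. So $X$ is good with probability $2e^{-2}\pm o(1)>0.27$.

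For $\xi\in\{0,1\}^{kN}$, form $X_\xi$ by adding $\xi_iM/2$ to the $i$th element. This is again a uniform instance. Suppose $X$ is good, and let $y$ be the indicator vector of its special tuple. Then $X_\xi$ has zero or one solution, and that number is $\langle\xi,y\rangle+c_X\bmod 2$ for a fixed bit $c_X$.

By Markov's inequality, the algorithm's error over uniform $\xi$ and its own coins exceeds $0.45$ for at most $2/9$ of all $X$. So with probability at least $0.04$, the instance is good and we can predict $\langle\xi,y\rangle+c_X$ with probability at least $0.55$.

From such a predictor, the Goldreich–Levin algorithm [GL89] produces a list containing $y$ with probability at least $1/2$. It uses $(kN)^{O(1)}$ time and calls. We run it for both values of $c_X$ and check every candidate. ∎

Lemma 6.1 as just proved finds a tuple with sum zero modulo $M/2$, and we must also check its sum modulo $M$. Replacing $X$ by a random $X_\xi$ changes neither its special tuple nor the distribution of the procedure's view, if the procedure begins by applying its own random shift. We include that shift. The bit $c_X$ is then uniform and independent of success. We also repeat Goldreich–Levin until it succeeds with probability $0.9$. The overall success probability is at least $\frac12(0.27-\frac29)\cdot0.9>1/50$, as stated.

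**Lemma 6.2.** *Fix an integer $w\ge4$, and let $q=\lceil2\lg M/w\rceil$. Under the hypothesis of Lemma 6.1, for every $H\ge1$ with $K=q(kw)^H\le N$, there is a $(K,\,H\lg M,\,N^{\sigma'})$-balancer, where $\sigma'=\sigma+2k/w+O(1)$.*

*Proof.* The inputs are uniform modulo $M^H$. Place $q$ of them at each leaf of a tree of arity $kw$ and height $H$. Let $S=2^q$.

Each node of height $i$ will hold $S$ distinct subsets of the inputs below it, all with sum zero modulo $M^i$. These subsets will depend only on random coins and on the lowest $i$ base-$M$ digits of the inputs. A leaf holds all its subsets.

At a node of height $i+1$, divide the children into $k$ bundles of $w$. Choosing one subset from each child in a bundle gives $S^w\ge M^2$ distinct unions. Label each union by its sum divided by $M^i$, reduced modulo $M$.

Condition on the lower digits and the earlier coins. Two distinct unions differ in some input, and the next digit of that input is uniform. So their labels agree with probability $1/M$. By Lemma 2.3, the label of a random union has expected distance at most $M^{-1/2}\le N^{-5}$ from uniform. There are at most $N$ bundles. With probability $1-o(1)$, all these distances are at most $N^{-2}$.

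Draw $N$ unions from each of the $k$ bundles, and run the search algorithm on their labels. With probability at least $1/60$, this gives a subset with sum zero modulo $M^{i+1}$. Make $120S$ independent trials. By the Chernoff bound, at least $S$ succeed, except with probability $e^{-S/4}$.

The resulting subsets are distinct unless some union from the first bundle is drawn twice. Since $S^2\le4M$, this has probability at most $(120SN)^2/S^w=O(N^2/M)$. Both failure probabilities remain $o(1)$ after a union bound over the nodes.

The difference of two subsets at the root is a signing with sum zero modulo $M^H$. The time is $SN^{\sigma+O(1)}$, and $S\le2N^{2k/w}$. ∎

**Proof of Theorem 1.6.** Suppose there is an algorithm with exponent $\sigma=(1-\epsilon)k/(\lambda\lg k)$. Take $w=\lceil\lg^2k\rceil$. For large $k$,
$$\mu:=\frac{k}{\sigma'\lg(kw)}=\frac{(1+o_k(1))\lambda}{1-\epsilon}>\lambda\ge1 .$$
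Fix $\epsilon_1\in(0,1)$, and take $\delta$ from Theorem 5.1 for $\epsilon_1$ and $\mu$.

Let $a$ be a large constant, and let $N=\Theta(n^a)$ be a power of two. Apply Lemma 6.2 with the largest $H$ for which $K\le n^\delta$. Then $K=\Theta(n^\delta)$ and $\lg q=o(\lg K)$, so
$$\frac{h}{\lg K\lg T}=\frac{Hk}{\sigma'(\lg q+H\lg(kw))}$$
tends to $\mu$ from below. The hypotheses of Theorem 5.1 therefore hold for large $n$.

We get worst-case discrepancy $2^{-(1-\epsilon_1-o(1))\mu a\sigma'\lg^2n}$ in time $O(n^{a\sigma'+c_1})$. Letting $a\to\infty$ and then $\epsilon_1\to0$ gives $\lambda_{\rm wc}\ge\mu$, a contradiction. ∎

**Corollary 6.3.** *The bounds for $k$-OV and $k$-XOR in Table 1 hold against success probability $0.9$.*

*Proof.* We map uniform $k$-SUM to each problem, preserving the number of solutions.

For $k$-OV, split the numbers into digits of about $\sqrt{\lg M}$ bits. Replace each element of the first list by one copy for every possible sequence of carries. There are $N^{o(1)}$ such sequences. Make one coordinate for each digit position and each combination of $k$ digits and two carries that violates the equation at that position. An element has a $1$ there exactly when it matches its own part of the combination. Orthogonal tuples then correspond to solutions together with their unique carries.

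For XOR, add the numbers using $k^2$ one-digit adders in base $N$. Keep the $k$ input lists, and give each adder a list of its at most $2N^2$ consistent wire assignments. Fix the initial wires and the final output digits to zero, and discard the top carries. Give every other wire its own block of coordinates, in which both of its endpoints write its value. The XOR is zero exactly when all the wires agree. This is an instance of $(k^2+k)$-XOR, and larger arities follow by adding lists that contain only the zero vector. ∎

## 7 Discussion and Future Work

The main remaining question is whether the worst-case side can also have a constant number of summands. Our pools contain $rJ$ members, which is not a constant. A reduction from a worst-case decision problem would also have to contend with the known barriers for such reductions [BT06, BRSV17].

Theorem 1.4 never gives worst-case discrepancy below $2^{-\lg^{7/3}n}$, however strong the average-case algorithm is. It would be interesting to transfer discrepancy $2^{-n^\epsilon}$ from random inputs to all inputs. That would base collision-resistant hashing on a much weaker assumption than the one in Corollary 1.5.

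Finally, our argument does not cover the uniform distribution for $k$-XOR. Lemma 3.2 relies on integer coefficients spreading out, and this has no analogue in characteristic two.
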